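\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title[Circular law for band matrices with atoms]{The circular law for random band matrices whose entries have atoms: the sharp bandwidth exponent $1/3$}
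\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider non-Hermitian random matrices with a doubly stochastic variance profile, bandwidth $b_n$, and subgaussian entries that may have atoms. We prove the circular law for every such profile when $b_n\geq n^{1/3}\log^Cn$, provided that some part of the entry law, however small, is continuous. The exponent $1/3$ is optimal. The same conclusion holds for every subgaussian law, discrete or not, when the rows and columns can be partitioned into complete square blocks of polylogarithmic size. In both cases a polylogarithmic bandwidth suffices if the profile has no small cuts. In particular, periodic band matrices with Rademacher entries obey the circular law at bandwidth $\log^Cn$, where bandwidth about $n^{0.92}$ was needed before. The proof shows that rescaling rows and columns cannot substantially decrease the regularized determinant, and then finds a rescaling that has no small singular values.
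\end{abstract}

\maketitle

\section{Introduction}

The empirical spectral distribution of an $n\times n$ matrix $M$ is
\[
\mu_M=\frac1n\sum_{i=1}^n\delta_{\lambda_i(M)}.
\]
If the entries are i.i.d.\ and centered with variance $1/n$, then $\mu_M$ converges to the uniform measure on the unit disk. This is the circular law, developed by Girko \cite{Girko} and Bai \cite{Bai} and proved in full generality by Tao and Vu \cite{TV10}. It survives random sparsification \cite{RT}. See \cite{BC} for a survey.

Tikhomirov \cite[Problem 9]{TikICM} asked whether it also survives when the variances form an arbitrary doubly stochastic matrix whose largest entry $1/b_n$ is polynomially small. The first results with polynomially sublinear $b_n$ concerned particular band matrices \cite{JJLO,Tik23}. Han \cite{Han24} treated all doubly stochastic profiles, with $b_n\geq n^{5/6+\epsilon}$ for Gaussian entries and $b_n\geq n^{8/9+\epsilon}$ for subgaussian entries of bounded density. Han and Song \cite{HS} have since shown that $b_n\to\infty$ is enough whenever the concentration function of the entries satisfies a Dini condition.

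That condition excludes atoms, and atoms really do change the answer. For every $\alpha<1/3$, Han and Song give profiles with $b_n>n^\alpha$ for which the spectrum collapses to the origin when the entries take the values $0,\pm\sqrt2$. To our knowledge, all positive results for a fixed law with atoms and $b_n=o(n)$ concern special geometries. They cover periodic full-block matrices \cite{JJLO}, now for $b_n/\log n\to\infty$ \cite{Han26}, and periodic scalar strips, for $b_n\geq n^\gamma$ with $\gamma>0.9206\ldots$ in the Rademacher case \cite{Han25}.

This paper proves the circular law in the presence of atoms down to the exponent $1/3$.

\subsection{Circular law for general models}

\begin{definition}[General model]\label{def:model}
Let $\xi$ be a fixed real or complex subgaussian variable with $\E\xi=0$ and $\E|\xi|^2=1$. Let $S=(s_{ij})$ be an $n\times n$ doubly stochastic matrix. We put $X=(\sqrt{s_{ij}}\,\xi_{ij})$, where the $\xi_{ij}$ are independent copies of $\xi$. The \emph{bandwidth} is $b_n=1/\max s_{ij}$. The \emph{connectivity} $\kappa(S)$ is the minimum of $1$ and of all positive numbers of the form $\sum_{i\in A,\,j\notin A}s_{ij}$ with $A\subset[n]$.
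\end{definition}

\begin{definition}\label{def:cont}
The variable $\xi$ \emph{has a continuous part} if its law dominates a nonzero measure $\nu$ such that $\nu\{x:|x-a|\leq t\}\leq Ct^\alpha$ for some $C,\alpha>0$ and all $a\in\C$, $t>0$.

The profile $S$ is \emph{tiled} if there are two partitions $[n]=\bigsqcup_aI_a=\bigsqcup_aJ_a$ and a constant $D>0$ such that $|I_a|=|J_a|\geq\log^5n$ and $s_{ij}\geq n^{-D}$ on every \emph{tile} $I_a\times J_a$.
\end{definition}

Any law with a nonzero absolutely continuous component, on $\C$ or on a line, has a continuous part. The rest of the law is unrestricted, so a Gaussian multiplied by an independent Bernoulli variable qualifies. Tiles need not lie on the diagonal, and they may carry a negligible share of the variance.

\begin{theorem}[Circular law for the general model]\label{thm:main}
There is an absolute constant $C_0$ with the following property. Let $X$ be as in Definition \ref{def:model}. Assume one of
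\begin{itemize}
\item[(a)] $\xi$ has a continuous part,
\item[(b)] $S$ is tiled,
\end{itemize}
and one of
\begin{itemize}
\item[(i)] $b_n\geq n^{1/3}\log^{C_0}n$,
\item[(ii)] $b_n\kappa(S)\geq\log^{C_0}n$.
\end{itemize}
Then $\mu_X$ converges in probability to the circular law.
\end{theorem}

Under (a) and (i) the profile is arbitrary, and under (b) the subgaussian law is arbitrary. In both cases (i) is sharp up to the logarithm.

\begin{theorem}[Sharpness]\label{thm:sharp}
Suppose that $\Pp(\xi=0)>0$. Let $b_n\to\infty$ be even integers with $b_n^3\log b_n=o(n)$. There are doubly stochastic profiles of bandwidth $b_n$ for which $\mu_X$ converges in probability to the uniform measure on the disk of radius $2^{-1/2}$. These profiles are tiled if $b_n\geq2\log^5n$.
\end{theorem}

Failure below the exponent $1/3$ is due to Han and Song \cite{HS}. We include Theorem \ref{thm:sharp} only because we need an example inside each of the classes (a) and (b). Its chains of nearly complete graphs are modelled on a construction of Goel, Kapralov and Khanna \cite{GKK}.

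\begin{remark}[Comparison, and what is left open]
Case (a)(i) contains the main theorem of \cite{Han24}. For laws satisfying the Dini condition, \cite{HS} is stronger and needs only two moments. The new content of Theorem \ref{thm:main} lies in laws that violate that condition.

We expect (i) alone to be sufficient, but we have not proved this. The remaining case is a law without a continuous part, such as the Rademacher law, on a profile that is not tiled. We also do not know whether the exponent $1/3$ can be lowered when $|\xi|$ is bounded below.
\end{remark}

\subsection{Band matrices and products with discrete entries}

\begin{corollary}\label{cor:band}
Let $X$ be as in Definition \ref{def:model}. Suppose that, for a constant $c>0$ and an integer $h=h_n$, we have $s_{ij}\geq c/b_n$ whenever $j\equiv i+h+t\pmod n$ with $|t|\leq cb_n$. If $b_n\geq\log^{C_0+1}n$, then $\mu_X$ converges in probability to the circular law.
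\end{corollary}

This covers periodic and shifted periodic bands with Rademacher entries. The scalar band with such entries and growing bandwidth is listed as open in \cite{Han25,Han26}. The corollary settles it at all bandwidths above a power of $\log n$.

\begin{corollary}\label{cor:prod}
Let $X_1,\dots,X_m$ be independent $d\times d$ matrices with i.i.d.\ entries distributed as $\xi/\sqrt d$, where $\xi$ is as in Definition \ref{def:model}. Let $\nu$ be the empirical measure of all $m$-th roots of the eigenvalues of $X_1\cdots X_m$, and let $d\to\infty$. If $m\leq\exp(d^{c})$, where $c>0$ is an absolute constant, then $\nu$ converges in probability to the circular law. If $\xi$ has an atom and $m\geq\exp(C_\xi d^2)$, then $\nu$ converges in probability to $\delta_0$.
\end{corollary}

For entries with bounded density, \cite{Han24} proves the circular law for every $m$.

\subsection{Main ideas and outline}

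Let $Y=X-zI$. We must show that $\frac1n\log|\det Y|$ converges to
\[
U(z)=\tfrac12(|z|^2-1)\quad(|z|\leq1),\qquad U(z)=\log|z|\quad(|z|>1).
\]
The regularized determinant $\det(YY^*+\eta^2)$ is easy to compute and gives the upper bound. The lower bound is obstructed by singular values that can be exponentially small. Multiplying rows and columns by positive numbers changes these singular values drastically, but it changes the determinant only by a known factor. We therefore study the regularized log-determinant $F(\phi)$ of the matrix rescaled by factors $e^{\pm\phi}$, corrected by that known factor. Optimizing over scalings is familiar from Gurvits' notion of capacity \cite{Gurvits}.

The first half of the proof shows that $F(\phi)\geq F(0)-o(n)$ simultaneously for all $\phi$ in a large class. It uses no anti-concentration. The function $F$ is superadditive over the level sets of $\phi$. The derivative of $F$ across a level set concentrates once the weight of the corresponding cut is somewhat larger than $n/b_n^2$. Lighter cuts can occur only in $O(n/b_n)$ groups, as in the layer count of Even and Tarjan \cite{ET}, and each group costs about $n/b_n^2$. The total cost $n^2/b_n^3$ is $o(n)$ exactly above the exponent $1/3$.

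The second half finds a scaling in this class that has no small singular values. If some entries are continuous, a negative moment bound controls certain minors of $Y^{-1}$, and the scaling is then a shortest-path potential. A related union bound over submatrices appears in \cite{Tik23}. For discrete entries we first compare each tile with a slightly perturbed continuous one. This needs a least singular value bound under shifts of unrestricted norm, which we prove by the swapping method of Kahn, Koml\'os and Szemer\'edi \cite{KKS}.

Section \ref{sec:used} lists the external results and states the least singular value bound. Section \ref{sec:res} contains the resolvent and cut estimates, and Section \ref{sec:scale} the lower bound on $F$. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:proof}, the least singular value bound in Section \ref{sec:lsv}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

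\section{A list of used results}\label{sec:used}

We write $L=\log n$ and $b=b_n$, and we fix $z\neq0$. ``With high probability'' means with probability $1-o(1)$. Constants $C,c$ may depend on $z$, $\xi$ and $D$. The symbol $\tO(x)$ denotes a quantity bounded by $CL^{C'}x$, where $C'$ is absolute and does not depend on $C_0$. Under (i) or (ii) we have $L^{C_0}\leq b\leq n$. Hence $\tO(b^{-1/2})$ is below any prescribed power of $1/L$ once $C_0$ is large. Singular values are ordered as $\sigma_1\geq\sigma_2\geq\cdots$.

\subsection{Replacement, concentration and cut counting}

\begin{theorem}[{\cite[Theorem 2.1]{TV10}}]\label{thm:repl}
Let $X,G$ be random $n\times n$ matrices with $n^{-1}(\|X\|_\HS^2+\|G\|_\HS^2)$ bounded in probability. If $n^{-1}(\log|\det(X-zI)|-\log|\det(G-zI)|)\to0$ in probability for almost every $z$, then $\mu_X-\mu_G\to0$ in probability.
\end{theorem}

\begin{theorem}[{\cite[Theorem 6.7]{BLM}}]\label{thm:blm}
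Let $f$ be a real function of independent variables. Let $\delta_e(x)$ be the largest change in $f(x)$ that can be caused by changing the $e$-th variable. If $\sum_e\delta_e(x)^2\leq V$ for every $x$, then $\Pp(|f-\E f|>t)\leq2e^{-t^2/(2V)}$.
\end{theorem}

\begin{theorem}[\cite{Tropp}]\label{thm:tropp}
Let $Z_e$ be independent $N\times N$ random matrices of norm at most $r$.
\begin{enumerate}
\item If they are centered and both $\sum\E Z_eZ_e^*$ and $\sum\E Z_e^*Z_e$ have norm at most $V$, then $\Pp(\|\sum Z_e\|\geq t)\leq2N\exp(-t^2/(2V+2rt/3))$.
\item If they are positive semidefinite and $\sum\E Z_e\succeq\frac34I$, then $\sum Z_e\succeq\frac12I$ with probability at least $1-Ne^{-c/r}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{KS}]\label{thm:karger}
For every integer $t\geq1$, a connected weighted graph on $N$ vertices has at most $N^{2t}$ cuts of weight at most $t$ times the minimum.
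\end{theorem}

\subsection{The least singular value under an arbitrary shift}

The next theorem is proved in Section \ref{sec:lsv}. Earlier bounds of this kind, such as \cite{TV08,Jain}, depend on $\|M\|$ and restrict its size. Ours depends only on one of the smallest singular values of $M$.

\begin{theorem}\label{thm:lsv}
Given $D,p>0$, there are $C_1,C_2$ such that the following holds for large $n$. Let $k_0=\lceil C_1L\rceil\leq k\leq n$. Let $Z$ be a $k\times k$ matrix with independent entries such that
\[
|Z_{il}|\leq1,\qquad\Pp(|Z_{il}-Z'_{il}|\geq n^{-D})\geq p,
\]
where $Z'$ is an independent copy of $Z$. For any deterministic $M\in\C^{k\times k}$, put $\tau=\max(4n,\sigma_{k-k_0+1}(M))$. Then
\[
\Pp\bigl(\sigma_k(Z+M)\leq\tau^{-C_2L}\bigr)\leq n^{-3}.
\]
\end{theorem}

\section{Resolvent estimates and cuts}\label{sec:res}

In this section and the next we assume (i) or (ii), and we allow a slightly more general $X$. Its entries $x_{ij}$ are independent and centered, they vanish when $s_{ij}=0$, the variables $x_{ij}/\sqrt{s_{ij}}$ are uniformly subgaussian, and $\E|x_{ij}|^2=(1+O(1/n))s_{ij}$.

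For each entry choose an event of probability $n^{-5}$ containing $\{|x_{ij}|>L\sqrt{s_{ij}}\}$, and replace the entry on that event by its conditional mean. This preserves the assumptions, and with high probability it leaves $X$ unchanged. So we may assume
\[
|x_{ij}|\leq L\sqrt{s_{ij}}.
\]

Index rows by $[n]$ and columns by a second copy $[n]'$. Put
\[
Y=X-zI,\qquad H=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad R=(H-\ii\eta)^{-1}.
\]
The diagonal blocks of $R$ are $\ii\eta(YY^*+\eta^2)^{-1}$ and $\ii\eta(Y^*Y+\eta^2)^{-1}$. Its lower left block is $Y^*(YY^*+\eta^2)^{-1}$.

For a real function $\psi$ on $[n]\cup[n]'$, write $\Psi=\diag(\psi)$ and $\nabla_{ij}\psi=\psi_i-\psi_{j'}$. Define
\[
\cE(\psi)=\sum_{i,j}(s_{ij}+\delta_{ij})(\nabla_{ij}\psi)^2,\qquad \cE_Y(\psi)=\sum_{i,j}|Y_{ij}|^2(\nabla_{ij}\psi)^2\leq CL^2\cE(\psi).
\]
We identify a set $A\subset[n]\cup[n]'$ with its indicator function. Its \emph{cut} and \emph{excess} are
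\[
\cut(A)=\cE(A),\qquad\ex(A)=|A\cap[n]|-|A\cap[n]'|=\sum_{i,j}s_{ij}\nabla_{ij}A.
\]
With $E=\diag(I,-I)$, consider the real linear functional
\begin{equation}\label{eq:g}
g(\psi)=\ii\eta\Tr(\Psi ER)=\sum_j\psi_{j'}-\sum_i\psi_i+\sum_{i,j}(\nabla_{ij}\psi)Y_{ij}R_{j'i}.
\end{equation}
It vanishes on constants. Since $[\Psi,R]=-R[\Psi,H]R$, we have
\begin{equation}\label{eq:comm}
\|[\Psi,R]\|_\HS^2\leq2\eta^{-4}\cE_Y(\psi).
\end{equation}

\subsection{Fluctuations and means}

\begin{lemma}\label{lem:fluct}
For $L^{-3}\leq\eta\leq L$, every entry of $R$ has variance $\tO(1/b)$. Moreover, for some $\sigma=\tO(b^{-1/2})$, the functional $h=g-\E g$ satisfies
\begin{equation}\label{eq:subg}
\Pp\bigl(|h(\psi)|>t\sigma\sqrt{\cE(\psi)}\bigr)\leq2e^{-t^2}\qquad\text{for all }\psi\text{ and }t>0.
\end{equation}
\end{lemma}

\begin{proof}
Changing $x_{ij}$ adds to $H$ a matrix $\Delta$ supported at $(i,j')$ and $(j',i)$, of norm at most $2L\sqrt{s_{ij}}$. The new resolvent is $R'=R-R(\Delta-\Delta R'\Delta)R$. For any matrix $B$, put $W=RBR$. Then $\Tr(BR)$ changes by at most
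\begin{equation}\label{eq:change}
\tO(\sqrt{s_{ij}})(|W_{ij'}|+|W_{j'i}|)+\tO(s_{ij})(|W_{ii}|+|W_{j'j'}|).
\end{equation}
Each $s_{ij}$, and each row or column sum of the $s_{ij}^2$, is at most $1/b$. So the squares of \eqref{eq:change} sum to $\tO(1/b)\|W\|_\HS^2$. Taking $B$ to be a matrix unit and using Theorem \ref{thm:blm} proves the first claim.

Since $g$ vanishes on constants for every $Y$, we may take $B=(\Psi-\psi_i)E$ when we estimate the effect of $x_{ij}$ on $g(\psi)$. With $N=[\Psi,R]$, this choice gives
\begin{gather*}
W_{j'i}=(REN)_{j'i},\qquad W_{ii}=(REN)_{ii},\qquad W_{ij'}=-(NER)_{ij'},\\
W_{j'j'}=(REN)_{j'j'}-(\nabla_{ij}\psi)(RER)_{j'j'}.
\end{gather*}
The squares of \eqref{eq:change} now sum to $\tO(1/b)(\|N\|_\HS^2+\cE(\psi))$. By \eqref{eq:comm} this is $\tO(1/b)\cE(\psi)$, and Theorem \ref{thm:blm} applies again.
\end{proof}

Let $v=v(\eta)$ be the unique positive solution of $(\eta+v)^2+|z|^2=1+\eta/v$, and put $\omega=\eta+v$. Then $v=(\omega+|z|^2/\omega)^{-1}\leq\min(1,1/\eta)$. Also $v^2\to(1-|z|^2)_+$ as $\eta\to0$.

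\begin{proposition}\label{prop:mean}
For $\eta=L^{-3}$, we have $n^{-1}\log\det(YY^*+\eta^2)\to2U(z)$ in probability. Uniformly in $A$,
\[
\E g(A)=-\eta v\ex(A)+\tO(b^{-1/2})\cut(A).
\]
\end{proposition}

\begin{proof}
At first let $L^{-3}\leq\eta\leq L$. Expand $R$ to first order about the resolvent in which $x_{ij}$ is set to zero, which is independent of $x_{ij}$. Then replace that resolvent by $R$ again and use Lemma \ref{lem:fluct} to factor the expectation. For every index $u$ this gives
\begin{equation}\label{eq:ibp}
\E x_{ij}R_{j'u}=-s_{ij}\E R_{j'j'}\E R_{iu}+O(s_{ij}\E|R_{j'i}R_{j'u}|)+\tO(s_{ij}b^{-1/2}).
\end{equation}
By Cauchy--Schwarz, the middle terms sum over $j$ to $O(b^{-1}\eta^{-2})$.

Write $\E R_{uu}=\ii a_u$, so that $0<a_u\leq1/\eta$. Put $\alpha_i=\eta+\sum_js_{ij}a_{j'}$ and $\alpha_{i'}=\eta+\sum_js_{ji}a_j$. Insert \eqref{eq:ibp} and its counterpart for columns into rows $i$ and $i'$ of $(H-\ii\eta)R=I$. We obtain
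\begin{equation}\label{eq:dyson}
-\begin{pmatrix}\ii\alpha_i&z\\\bar z&\ii\alpha_{i'}\end{pmatrix}\begin{pmatrix}\E R_{iu}\\\E R_{i'u}\end{pmatrix}=\begin{pmatrix}\delta_{iu}\\\delta_{i'u}\end{pmatrix}+\tO(b^{-1/2}).
\end{equation}
The inverse of the $2\times2$ matrix has norm at most $1/\eta$. Hence $a_i=(\alpha_i+|z|^2/\alpha_{i'})^{-1}+\tO(b^{-1/2})$, and likewise with $i$ and $i'$ exchanged. The main terms here are at least $cL^{-3}$.

We use a contraction argument in the spirit of \cite{HRS}. Let $\theta=\max_u|\log(a_u/v)|$. The map $s\mapsto\log(\eta+e^s)$ is $(1+\eta^2)^{-1}$-Lipschitz on $\{e^s\leq1/\eta\}$. By double stochasticity, $|\log(\alpha_u/\omega)|\leq\theta/(1+\eta^2)$ for every $u$. Therefore $\theta\leq\theta/(1+\eta^2)+\tO(b^{-1/2})$, and so $\theta=\tO(b^{-1/2})$. Returning to \eqref{eq:dyson} and Lemma \ref{lem:fluct}, we find that each entry of
\begin{equation}\label{eq:local}
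R-\frac1{\omega^2+|z|^2}\begin{pmatrix}\ii\omega I&-zI\\-\bar zI&\ii\omega I\end{pmatrix}
\end{equation}
has second moment $\tO(1/b)$.

The function $f(\eta)=\log(\omega^2+|z|^2)-v^2$ satisfies $f'=2v$ and $f(0+)=2U(z)$. The derivative of $n^{-1}\log\det(YY^*+\eta^2)$ is $2n^{-1}\sum_i\Im R_{ii}$. At $\eta=L$ both functions equal $2\log L+o(1)$ in probability. Integrating the estimate on \eqref{eq:local} from $L^{-3}$ to $L$ proves the first claim.

Finally, \eqref{eq:ibp} with $u=i$ and \eqref{eq:local} give
\[
\E Y_{ij}R_{j'i}=v^2s_{ij}+\frac{|z|^2}{\omega^2+|z|^2}\delta_{ij}+\tO(b^{-1/2})(s_{ij}+\delta_{ij}).
\]
Insert this into \eqref{eq:g} and use $1-v^2-|z|^2/(\omega^2+|z|^2)=\eta v$.
\end{proof}

\subsection{Estimates that hold for all cuts at once}

From now on
\[
\eta=L^{-3},\qquad\varepsilon=L^{-11},\qquad w=bL^{-12}.
\]
Under (i), call $A$ \emph{thick} if $\cut(A)\geq w$ and \emph{thin} otherwise. Under (ii), call every set thick.

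Let $\cL$ be the symmetric matrix of the quadratic form $\cE$, and put $T=\left(\begin{smallmatrix}0&S\\S^{\mathsf T}&0\end{smallmatrix}\right)$. Then $0\preceq I-T\preceq\cL\preceq4I$ and $\Tr T^2\leq2n/b$. Consequently
\begin{equation}\label{eq:low}
\cL\text{ has at most }8n/b\text{ eigenvalues below }1/2.
\end{equation}

\begin{lemma}\label{lem:unif}
Let $h$ be a random linear functional satisfying \eqref{eq:subg} with $\sigma=\tO(b^{-1/2})$. With high probability, $|h(A)|\leq\varepsilon\cut(A)$ for every thick $A$.
\end{lemma}

\begin{proof}
Assume (i), and write $h(A)=h((I-T)A)+h(TA)$. With high probability $|h(\{u\})|\leq2\sigma L$ for every index $u$. Since $\|(I-T)A\|_1\leq2\cut(A)$, the first term is then at most $4\sigma L\cut(A)$.

For the second term, let $(e_r)$ be an orthonormal eigenbasis of $\cL$ with eigenvalues $\mu_r$. If $\mu_r=0$, then $Te_r=e_r$ and $h(e_r)=0$ almost surely. Thus
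\[
h(T\psi)^2\leq\Xi\,\cE(\psi)\quad\text{for all }\psi,\qquad\Xi=\sum_{\mu_r>0}h(Te_r)^2/\mu_r.
\]
If $\mu_r\geq1/2$, we use $\cE(Te_r)\leq4\|Te_r\|^2$. If $\mu_r<1/2$, we use $\cE(Te_r)\leq2\mu_r+8\|(I-T)e_r\|^2\leq18\mu_r$ and \eqref{eq:low}. Together these give $\E\Xi\leq C\sigma^2n/b$. So with high probability $\Xi\leq\sigma^2L^2n/b$. For thick $A$ it follows that
\[
|h(TA)|\leq\sigma L\sqrt{n/(bw)}\cut(A)=\tO(\sqrt{n/b^3})\cut(A).
\]
By (i), this proves the claim.

Now assume (ii). Both $h(A)$ and $\cut(A)$ are additive over the connected components of the bipartite graph with weights $s_{ij}+\delta_{ij}$, so it suffices to treat subsets of one component. Every positive cut is at least $\kappa=\kappa(S)$, because a set separating some $i$ from $i'$ has cut at least $1$. For an integer $t\geq2$, Theorem \ref{thm:karger} shows that at most $2(2n)^{2t}$ subsets have cut in $[(t-1)\kappa,t\kappa)$. Each of them violates the claim with probability at most $2\exp(-(t-1)\kappa\varepsilon^2/\sigma^2)\leq2e^{-(t-1)L^2}$. Sum over $t$ and over the components.
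\end{proof}

\begin{proposition}\label{prop:good}
With high probability all of the following hold.
\begin{enumerate}
\item $\|Y\|\leq2L$.
\item Every principal submatrix of $X$ of size at most $5w$ has norm at most $|z|/2$.
\item Every thick $A$ satisfies $g(A)\geq-\eta\ex(A)_+-2\varepsilon\cut(A)$.
\item Every thick $A$ satisfies $\cE_Y(A)\geq c\cut(A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Item (1) follows from Theorem \ref{thm:tropp}(1). For fixed unit vectors $x,y$, Hoeffding's inequality gives $\Pp(|x^*Xy|\geq|z|/4)\leq4e^{-cb/L^2}$. Nets on all supports of size at most $5w$ contain $(Cn)^{5w}=e^{O(bL^{-11})}$ pairs in total, which proves (2). Item (3) combines Lemma \ref{lem:fluct}, Proposition \ref{prop:mean} and Lemma \ref{lem:unif}.

For (4), note that $|Y_{ij}|^2\geq c(|x_{ij}|^2+\delta_{ij})$. It is therefore enough to bound the form $\cE'$ with weights $|x_{ij}|^2+\delta_{ij}$ from below. Under (ii), a fixed set satisfies $\cE'(A)\geq\frac12\cut(A)$ with probability at least $1-e^{-cb\cut(A)/L^2}$, by the scalar case of Theorem \ref{thm:tropp}(2). The union bound from Lemma \ref{lem:unif} finishes this case.

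Under (i) we use effective resistances, following \cite{SS}. For $s_{ij}>0$ put $r_{ij}=\sum_{\mu_r>0}(\nabla_{ij}e_r)^2/\mu_r$, and call $(i,j)$ \emph{weak} if $r_{ij}>bL^{-4}$. Eigenvalues $\mu_r\geq1/2$ contribute at most $4$ to $r_{ij}$. By \eqref{eq:low}, the other eigenvalues contribute at most $8n/b$ to $\sum s_{ij}r_{ij}$. So the weak pairs have total $s$-weight at most $16nL^4/b^2\leq w/4$.

Let $\cE''$ be obtained from $\cE'$ by replacing $|x_{ij}|^2$ with $s_{ij}$ on weak pairs. Conjugate its matrix by $\cL^{-1/2}$ on the range of $\cL$. Each random summand then has norm $|x_{ij}|^2r_{ij}\leq L^{-2}$, and the deterministic summands can be split into equally small pieces. Theorem \ref{thm:tropp}(2) gives $\cE''\geq\frac12\cE$ with high probability. Hence $\cE'(A)\geq\frac12\cut(A)-w/4\geq\frac14\cut(A)$ for thick $A$.
\end{proof}

\section{The regularized determinant under diagonal scaling}\label{sec:scale}

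For a real function $\phi$ on $[n]\cup[n]'$, let $Y_\phi$ have entries $e^{\nabla_{ij}\phi}Y_{ij}$, and define
\[
F(\phi)=F_Y(\phi)=\log\det(Y_\phi Y_\phi^*+\eta^2)-2\sum_i\phi_i+2\sum_j\phi_{j'}.
\]
We use the same definition for other square matrices. By the Cauchy--Binet formula,
\begin{equation}\label{eq:CB}
e^{F(\phi)}=\sum_{|I|=|J|}\eta^{2|I|}\exp\Bigl(2\sum_{j\in J}\phi_{j'}-2\sum_{i\in I}\phi_i\Bigr)|\det Y_{I^c,J^c}|^2.
\end{equation}
In particular $F$ is convex and is unchanged by adding a constant to $\phi$. Its derivative at $0$ is $2g$. If $\|Y_\phi^{-1}\|\leq1$, then
\begin{equation}\label{eq:Fdet}
F(\phi)=2\log|\det Y|+\log\det\bigl(I+\eta^2(Y_\phi Y_\phi^*)^{-1}\bigr)\leq2\log|\det Y|+n\eta^2.
\end{equation}

\begin{lemma}\label{lem:super}
If $\psi^1,\dots,\psi^r$ are nondecreasing functions of one function $\phi$, then
\[
F\Bigl(\sum_s\psi^s\Bigr)-F(0)\geq\sum_s\bigl(F(\psi^s)-F(0)\bigr).
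\]
If $\|Y\|\leq2L$ and $0\leq\psi\leq1$, then $F(\psi)-F(0)\geq2g(\psi)+cL^{-10}\cE_Y(\psi)$.
\end{lemma}

\begin{proof}
Up to a linear term, $F(\phi)=\log\det(Z_0e^{-2\diag\phi}Z_0^*)$, where $Z_0=(\eta I,\,Y)$. Let $P$ be the orthogonal projection onto the range of $Z_\phi^*$, where $Z_\phi=(\eta I,\,Y_\phi)$. Differentiating twice gives
\[
D^2F(\phi)[\psi,\chi]=2\sum_{u,v}|P_{uv}|^2(\psi_u-\psi_v)(\chi_u-\chi_v).
\]
This is nonnegative when $\psi$ and $\chi$ are nondecreasing functions of one function. Integrating over $\{s\psi+t\chi:0\leq s,t\leq1\}$ proves the first claim for $r=2$, and induction gives the general case.

For the second claim, put $N_\phi=\binom{Y_\phi}{-\eta I}$. Then $Z_\phi N_\phi=0$, so $Z_\phi\Psi N_\phi=Z_\phi P\Psi(I-P)N_\phi$. The left side has entries $\eta(\nabla_{ij}\psi)(Y_\phi)_{ij}$. Therefore
\[
D^2F(\phi)[\psi,\psi]=4\|P\Psi(I-P)\|_\HS^2\geq\frac{4\eta^2\cE_{Y_\phi}(\psi)}{(\eta^2+\|Y_\phi\|^2)^2}.
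\]
For $\phi=t\psi$ with $0\leq t\leq1$, we have $\|Y_\phi\|\leq2eL$ and $\cE_{Y_\phi}\geq e^{-2}\cE_Y$. Now apply Taylor's formula.
\end{proof}

The derivative $g$ need not concentrate across thin cuts. The next lemma shows that such cuts do little harm, however much $\phi$ jumps across them.

\begin{lemma}\label{lem:thin}
Assume items (1) and (2) of Proposition \ref{prop:good}. Let $A\subset A^+$ be thin sets with $|A^+\setminus A|\leq b/2$. Suppose that $\psi$ equals a constant $u\geq0$ on $A$ and vanishes outside $A^+$. Then $F(\psi)\geq F(0)-Cb/L$.
\end{lemma}

\begin{proof}
Let $B=A^+\setminus A$. Each index in $B$ sends $s$-weight at least $1/2$ outside $B$, and all this weight crosses the cut of $A$ or of $A^+$. Hence $|B|\leq4w$. Let $V_0$ be the set of $i\in[n]$ for which $\{i,i'\}$ meets $B$ or is split by $A$. Then $|V_0|\leq5w$, and so $\|Y_{V_0,V_0}^{-1}\|\leq2/|z|$.

Let $W$ be the Schur complement of $Y_{V_0,V_0}$ in $Y$, indexed by $V=[n]\setminus V_0$. On $V\cup V'$ the function $\psi$ equals $uA_0$, where the set $A_0=A\cap(V\cup V')$ splits no pair $\{i,i'\}$. Keeping only the terms with $I,J\subset V$ in \eqref{eq:CB} gives
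\[
F(\psi)\geq2\log|\det Y_{V_0,V_0}|+F_W(uA_0)\geq F_W(uA_0)-Cw.
\]
We have $\|W\|\leq CL^2$, and $Y$ differs from $W\oplus0$ by a matrix of rank at most $5w$. By interlacing, $F_W(0)\geq F(0)-Cw\log L$. Also $W-Y_{V,V}$ has rank at most $5w$ and norm at most $CL^2$, so $\cE_W(A_0)\leq CwL^4$.

Apply \eqref{eq:g} and \eqref{eq:comm} to $W$. By Cauchy--Schwarz, the derivative of $F_W(uA_0)$ at $u=0$ is at least $-C\eta^{-2}\cE_W(A_0)\geq-CwL^{10}$. Convexity now gives
\[
F_W(uA_0)\geq F_W(0)-CwL^{11}\qquad(0\leq u\leq3L).
\]

For larger $u$, the scaling multiplies one off-diagonal block of $W$ by $e^u$ and the other by $e^{-u}\leq n^{-3}$. Let $W'$ be $W$ with the second block set to zero. The function $s\mapsto\log(s^2+\eta^2)$ is $\eta^{-1}$-Lipschitz, so $|F_W(uA_0)-F_{W'}(uA_0)|\leq1$ for $u\geq3L$. The function $u\mapsto F_{W'}(uA_0)$ is convex and bounded as $u\to-\infty$, hence nondecreasing. So the last display holds for all $u\geq0$, with a larger constant. Finally, $wL^{11}=b/L$.
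\end{proof}

\begin{proposition}\label{prop:scale}
Assume the conclusions of Proposition \ref{prop:good}. Let $(q_{ij})$ be a nonnegative matrix with $\sum q_{ij}\leq Cn$ such that
\begin{equation}\label{eq:q}
\ex(A)\leq\sum_{i,j}q_{ij}(\nabla_{ij}A)_++2\varepsilon\cut(A)\qquad\text{for all thick }A.
\end{equation}
Suppose that $\nabla_{ij}\phi\leq CL^2$ whenever $q_{ij}>0$. Then $F(\phi)\geq F(0)-O(n/L)$.
\end{proposition}

\begin{proof}
Order the $2n$ indices by decreasing value of $\phi$, and let $A_t$ consist of the first $t$ of them. Up to a constant, $\phi=\sum_{t=1}^{2n-1}u_tA_t$ with all $u_t\geq0$. Let $\phi^0$ be the sum of the terms with $A_t$ thick. Divide the range of $t$ into $O(n/b)$ intervals of length at most $b/2$. For each interval, form the sum of its terms with $A_t$ thin. Lemma \ref{lem:thin} applies to each such sum, so Lemma \ref{lem:super} gives
\[
F(\phi)\geq F(\phi^0)-O(n/L).
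\]

Now write $\phi^0=\sum_{l\geq0}\psi^l$, where $\psi^l=\min((\phi^0-l)_+,1)$. Every nontrivial superlevel set of $\psi^l$ is thick. Integrate items (3) and (4) of Proposition \ref{prop:good} and \eqref{eq:q} over these sets. The result is
\[
g(\psi^l)\geq-C\varepsilon\sum_{i,j}|Y_{ij}|^2|\nabla_{ij}\psi^l|-\eta\sum_{i,j}q_{ij}(\nabla_{ij}\psi^l)_+.
\]
Also $\sum_l(\nabla_{ij}\psi^l)_+=(\nabla_{ij}\phi^0)_+\leq(\nabla_{ij}\phi)_+$. Both parts of Lemma \ref{lem:super} therefore give
\[
F(\phi^0)-F(0)\geq\sum_{i,j}|Y_{ij}|^2\sum_l\Bigl(cL^{-10}|\nabla_{ij}\psi^l|^2-CL^{-11}|\nabla_{ij}\psi^l|\Bigr)-C\eta L^2n.
\]
For fixed $(i,j)$, all but two of the numbers $|\nabla_{ij}\psi^l|$ are $0$ or $1$, and those contribute nonnegatively. The two others contribute at least $-CL^{-12}$. Since $\|Y\|_\HS^2\leq4nL^2$ and $\eta=L^{-3}$, the proof is complete.
\end{proof}

\section{Circular law for general profiles}\label{sec:proof}

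\subsection{A scaling without small singular values}

\begin{lemma}\label{lem:balance}
Let $W$ be an almost surely invertible $N\times N$ matrix with independent entries, where $N\leq2n$. Let $\mathcal N\subset[N]^2$, and suppose that for a constant $\beta>0$,
\[
\sup_{a\in\C}\E|W_{ij}-a|^{-\beta}\leq e^{CL^2}\qquad((i,j)\in\mathcal N).
\]
With probability at least $1-1/n$ there is $\phi$ such that $\|W_\phi^{-1}\|\leq1$ and $\nabla_{ij}\phi\leq C'L^2$ for all $(i,j)\in\mathcal N$.
\end{lemma}

\begin{proof}
Put $G=W^{-1}$. Consider a sequence $(i_1,j_1),\dots,(i_l,j_l)$ in $\mathcal N$ and the matrix $\mathsf G=(G_{j_ri_s})_{r,s\leq l}$. If a row index or a column index repeats, then $\det\mathsf G=0$. Otherwise let $c_r$ be the minor of $W$ obtained by deleting rows $i_1,\dots,i_r$ and columns $j_1,\dots,j_r$. Jacobi's identity gives $|\det\mathsf G|=|c_l/c_0|$.

Each $c_{r-1}$ is an affine function of $W_{i_rj_r}$ with slope $\pm c_r$, and it does not involve the earlier variables of the sequence. Integrating these variables in order gives $\E|\det\mathsf G|^\beta\leq e^{ClL^2}$. There are at most $N^{2l}$ sequences of length $l$. By Markov's inequality, for some $K=e^{O(L^2)}$ and with probability at least $1-1/n$,
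\begin{equation}\label{eq:minors}
|\det\mathsf G|\leq K^l\qquad\text{for all sequences of all lengths }l\leq N.
\end{equation}

Define $\Lambda_1=2K$ and $\Lambda_{l+1}=(2N)^{1/l}\Lambda_l$, so that $\log\Lambda_N=O(L^2)$. We claim that \eqref{eq:minors} implies
\begin{equation}\label{eq:cycle}
\prod_{r=1}^l|G_{j_ri_{r+1}}|\leq\Lambda_l^l\qquad(i_{l+1}=i_1)
\end{equation}
for all sequences of length $l\leq N$. Suppose not, and take a shortest counterexample, with product $\mu^l$ and $\mu>\Lambda_l$. Conjugate $\mathsf G$ by a positive diagonal matrix so that all entries in the cyclic positions $(r,r+1)$ have modulus $\mu$. Any other entry, together with some of these, forms a cycle of length $l'<l$. Its modulus is therefore at most $\Lambda_{l'}^{l'}/\mu^{l'-1}\leq\mu/(2N)$. Thus the conjugated matrix is $\mu$ times the sum of a unitary matrix and a matrix of norm at most $1/2$. This gives $|\det\mathsf G|\geq(\mu/2)^l>K^l$, a contradiction.

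Finally, put $\lambda=\log(N\Lambda_N)$ and consider the system
\[
\phi_i-\phi_{j'}\leq\lambda\quad((i,j)\in\mathcal N),\qquad\phi_{j'}-\phi_i\leq-\log(N|G_{ji}|)\quad(G_{ji}\neq0).
\]
By \eqref{eq:cycle}, the right sides have a nonnegative sum around every simple cycle of constraints. So shortest-path distances provide a solution. For this solution every entry of $W_\phi^{-1}$ has modulus at most $1/N$.
\end{proof}

\subsection{Laws with a continuous part}

By Proposition \ref{prop:mean}, $2\log|\det Y|\leq F(0)=2nU(z)+o(n)$ with high probability. In each of the cases (a) and (b) we shall prove that, for almost every $z$ and with high probability,
\begin{equation}\label{eq:goal}
\log|\det Y|\geq nU(z)-o(n).
\end{equation}
The complex Ginibre matrix $G$ is a special case of (a)(i), and $\E\|X\|_\HS^2=\E\|G\|_\HS^2=n$. Theorem \ref{thm:repl} and the circular law for $G$ then give Theorem \ref{thm:main}.

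\begin{proof}[Proof of Theorem \ref{thm:main} in case (a)]
By Fubini's theorem, for almost every $z$ the matrix $Y$ is almost surely invertible for all $n$. Fix such a $z$. Let $\nu$ be as in Definition \ref{def:cont} and put $p=\nu(\C)$. There are independent Bernoulli$(p)$ variables $\chi_{ij}$ such that $\xi_{ij}$ has law $\nu/p$ given $\chi_{ij}=1$. Set
\[
q_{ij}=p^{-1}\chi_{ij}s_{ij}\mathbf 1\{s_{ij}\geq n^{-4}\},\qquad h(\psi)=\sum_{i,j}(q_{ij}-\E q_{ij})\nabla_{ij}\psi.
\]
By Hoeffding's inequality, $h$ satisfies \eqref{eq:subg} with $\sigma=O(b^{-1/2})$. The pairs with $s_{ij}<n^{-4}$ have total weight at most $n^{-2}$, while a thick set with positive cut has cut at least $1/n$. So Lemma \ref{lem:unif} shows that \eqref{eq:q} holds with high probability.

Condition on $\chi$, and apply Lemma \ref{lem:balance} to $Y$ with $\mathcal N=\{q_{ij}>0\}$ and $\beta=\alpha/2$. For the resulting $\phi$, inequality \eqref{eq:Fdet} and Proposition \ref{prop:scale} give
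\[
2\log|\det Y|\geq F(\phi)-n\eta^2\geq F(0)-o(n).
\]
This is \eqref{eq:goal}.
\end{proof}

\subsection{Tiled profiles}

Let $C_3$ be a large constant, and put $\ell=\lceil C_3L^2\rceil$ and $\zeta=e^{-C_3L^2}$. The next lemma compares a tile with a bordered perturbation of itself.

\begin{lemma}\label{lem:tile}
Let $Z$ be the restriction of $X$ to a tile of size $k$. Let $M\in\C^{k\times k}$ be arbitrary, and let $\Gamma\in\C^{k\times k}$ and $B,B'\in\C^{k\times\ell}$ have entries of modulus one. With probability at least $1-2n^{-3}$,
\[
\left|\det\begin{pmatrix}Z+M+\zeta\Gamma&B\\B'^{\mathsf T}&0\end{pmatrix}\right|\leq e^{CL^4}|\det(Z+M)|.
\]
\end{lemma}

\begin{proof}
Condition on the event that $|\xi_{ij}|\leq L$ throughout the tile, which fails with probability at most $n^{-3}$. Then Theorem \ref{thm:lsv} applies. Assume its conclusion, and write $\sigma_r=\sigma_r(Z+M)$.

If $\tau=4n$, then every $\sigma_r$ is at least $e^{-2C_2L^2}$. If $\tau>4n$, then $\sigma_r\geq\tau/2\geq\sqrt\tau$ for $r\leq k-k_0$. In this case the last $\ell$ singular values have product at least $\tau^{(\ell-k_0)/2-C_2Lk_0}\geq1$. So in both cases
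\[
\sigma_{k-\ell}\geq n^2\zeta,\qquad\prod_{r>k-\ell}\sigma_r\geq e^{-CL^4}.
\]
In modulus, the bordered determinant equals $\det(B^*B)^{1/2}\det(B'^*B')^{1/2}\leq n^\ell$ times the determinant of a $(k-\ell)$-dimensional compression of $Z+M+\zeta\Gamma$. It is therefore at most $n^\ell\prod_{r\leq k-\ell}(\sigma_r+n\zeta)\leq en^\ell\prod_{r\leq k-\ell}\sigma_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} in case (b)]
Let there be $m\leq n/L^5$ tiles, of sizes $k_a$. For each tile take $\Gamma_a,B_a,B'_a$ as in Lemma \ref{lem:tile}, with all entries independent and uniform on the unit circle. To \emph{modify} tile $a$ means to add $\zeta\Gamma_a$ on $I_a\times J_a$, to append $\ell$ columns that equal $B_a$ on $I_a$, and to append $\ell$ rows that equal $B_a'^{\mathsf T}$ on $J_a$. All other new entries are zero. Let $\widehat Y$ be obtained from $Y$ by modifying every tile.

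\emph{Step 1: comparison of $Y$ with $\widehat Y$.} Undo the modifications one tile at a time. At each step, condition on everything except the entries of $X$ in the current tile. Let $Q$ be the submatrix left after deleting the rows and columns of that tile and of its borders. If $Q$ is invertible, taking the Schur complement of $Q$ reduces the comparison of the two determinants to Lemma \ref{lem:tile}. If it is not, apply the lemma with $Q+tI$, let $t\to0$, and use Fatou's lemma. A union bound over the tiles shows that with high probability
\begin{equation}\label{eq:hybrid}
\log|\det Y|\geq\log|\det\widehat Y|-CmL^4=\log|\det\widehat Y|-o(n).
\end{equation}

\emph{Step 2: scaling $\widehat Y$.} The determinant of $\widehat Y$ is a nonzero polynomial in the circle-valued variables, so it is almost surely nonzero. Apply Lemma \ref{lem:balance} with $\beta=1/2$, taking for $\mathcal N$ all tile and border positions. We obtain a scaling $\widehat\phi$, with $\nabla\widehat\phi\leq\lambda=O(L^2)$ on $\mathcal N$, such that
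\[
2\log|\det\widehat Y|\geq F_{\widehat Y}(\widehat\phi)-2n\eta^2.
\]
Let $\phi$ be the restriction of $\widehat\phi$ to the original indices, and let $F$ now refer to the $n\times n$ matrix $Y+\zeta\bigoplus_a\Gamma_a$. Since $\zeta^2\leq s_{ij}/n$ on the tiles, Sections \ref{sec:res} and \ref{sec:scale} apply to this matrix. Put $q_{ij}=1/k_a$ on $I_a\times J_a$ and $q_{ij}=0$ off the tiles. This matrix is doubly stochastic, so it satisfies \eqref{eq:q}. Hence $F(\phi)\geq2nU(z)-o(n)$ with high probability.

\emph{Step 3: removing the borders.} Put $r_a=\max_{i\in I_a}\phi_i$ and $c_a=\min_{j\in J_a}\phi_{j'}$, so that $c_a-r_a+\lambda\geq0$. On the border columns of tile $a$ we have $\widehat\phi\geq r_a-\lambda$, and on its border rows $\widehat\phi\leq c_a+\lambda$. In \eqref{eq:CB} for $\widehat Y$, keep only the terms in which all border rows and columns are deleted. This gives
\[
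F_{\widehat Y}(\widehat\phi)\geq F(\phi)-2\ell\sum_a(c_a-r_a)-C\ell mL^2.
\]
On the other hand, the single term $I=J=[n]$ in \eqref{eq:CB} gives
\[
F(\phi)\geq2n\log\eta+2\sum_ak_a(c_a-r_a).
\]
With $\delta=\ell/L^5=O(L^{-3})$ we have $\ell\leq\delta k_a$, and so
\[
2\ell\sum_a(c_a-r_a)\leq2\delta\sum_ak_a(c_a-r_a+\lambda)\leq\delta F(\phi)+O(n/L).
\]
Therefore $F_{\widehat Y}(\widehat\phi)\geq(1-\delta)F(\phi)-O(n/L)\geq2nU(z)-o(n)$. Together with Step 2 and \eqref{eq:hybrid}, this proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:band}]
Partition $[n]$ into intervals $I_a$ with lengths between $cb/3$ and $cb$, and put $J_a=I_a+h$ modulo $n$. This is a tiling. If $A\subset[n]$ is nonempty and proper, some interval $I$ of length $\lfloor cb\rfloor$ meets both $A$ and $A^c$. Each $j\in I+h$ then receives an edge of weight at least $c/b$ from the opposite side of the cut. The two directions across a cut carry equal weight, so $\kappa(S)\geq c^2/3$. Theorem \ref{thm:main} applies with (b) and (ii).
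\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:prod}]
The measure $\nu$ is the spectral distribution of the block cyclic matrix of size $n=md$ with blocks $X_1,\dots,X_m$. This matrix has bandwidth $d$, and its blocks are tiles when $d\geq\log^5n$. If $A$ has $a_t$ elements in the $t$-th group of indices, then
\[
\sum_{i\in A,\,j\notin A}s_{ij}=\sum_ta_t(d-a_{t+1})/d\geq\sum_t(a_t-a_{t+1})_+.
\]
The right side is at least $1$ unless all $a_t$ are equal. If they all equal some $a$ with $0<a<d$, the left side is at least $1/2$. So $\kappa(S)\geq1/2$, and (b) and (ii) hold when $m\leq\exp(d^c)$ with $c$ small.

If $\xi$ has an atom of mass $p$ and $mp^{d^2}\to\infty$, then with high probability some factor has all its entries equal. The product then has rank at most one, so $\nu(\{0\})\geq1-1/d$.
\end{proof}

\section{Least singular value under an arbitrary shift}\label{sec:lsv}

This section proves Theorem \ref{thm:lsv}. Write $\Delta=n^{-D}$. Each entry of $Z$ lies in any given open disk of radius $\Delta/2$ with probability at most $\sqrt{1-p}\leq1-p/2$. We start with a quantitative form of Odlyzko's lemma \cite{Odl}.

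\begin{lemma}\label{lem:odl}
Let $y\in\C^k$ have independent coordinates, each lying in any given open disk of radius $\Delta/2$ with probability at most $1-p'$. If a subspace $E$ has codimension $r$, then $\Pp(\dist(y,E)<\Delta/(2\sqrt k))\leq(1-p')^r$.
\end{lemma}

\begin{proof}
Take an $r\times k$ matrix with kernel $E$, and multiply it on the left by the inverse of an $r\times r$ submatrix of largest determinant in modulus. The result contains an identity submatrix, and by Cramer's rule all its entries have modulus at most $1$. On the event in question, each of its rows applied to $y$ has modulus less than $\Delta/2$. Condition on the coordinates of $y$ outside the identity submatrix. These $r$ events are then independent.
\end{proof}

Let $\gamma$ be the measure on $\C$ with density $(4\pi)^{-1}e^{-|t|^2/4}$, so that $\int e^{\ii\Re(\bar tx)}d\gamma(t)=e^{-|x|^2}$. Put $\widetilde Z=Z-Z'$. For a row index $i$, a vector $v\in\C^k$ and $\epsilon>0$, define
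\[
\Theta(t)=\sum_l\E\bigl[1-\cos\Re(\bar t\,\widetilde Z_{il}v_l/\epsilon)\bigr],\qquad\rho_i(v,\epsilon)=\int e^{-\Theta/2}d\gamma.
\]
Each summand of $\Theta$ has the form $1-|\varphi|^2$ for a characteristic function $\varphi$. Fourier inversion and the bound $|\varphi|\leq e^{-(1-|\varphi|^2)/2}$ give
\begin{equation}\label{eq:esseen}
\sup_a\Pp(|Z_iv-a|\leq\epsilon)\leq e\rho_i(v,\epsilon),
\end{equation}
where $Z_i$ is the $i$-th row.

Put $K=800$ and $\mu=1/(64K^2)$. A \emph{thinned copy} of row $i$ is a random row $y$ whose coordinates are independent copies of the $\widetilde Z_{il}$, each retained with probability $\mu$ and otherwise set to zero. It satisfies the hypothesis of Lemma \ref{lem:odl} with $p'=\mu p$. The next lemma is a variant of the level-set method of Hal\'asz \cite{Hal} and \cite{KKS}.

\begin{lemma}\label{lem:lazy}
Fix $\delta>0$, and let $k\geq C_1L$ with $C_1=C_1(\delta,p)$ large. Suppose that $|v_l|\geq n\epsilon/\Delta$ for at least $\delta k$ indices $l$, and that $\rho_i(v,\epsilon)\geq n^{-6}$. Then a thinned copy $y$ of row $i$ satisfies
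\[
\Pp(|yv|\leq L\epsilon)\geq200\rho_i(v,\epsilon).
\]
\end{lemma}

\begin{proof}
The function $\vartheta=\sqrt\Theta$ is even and continuous, and it is subadditive by Minkowski's inequality. The average of $\Theta$ over the unit disk is at least $p\delta k/2$. So $\vartheta$ takes every value in $[0,\sqrt{p\delta k/2}]$ on that disk.

Let $0<3Kr\leq\sqrt{p\delta k/2}$, and choose $t_1,\dots,t_K$ in the unit disk with $\vartheta(t_j)=3jr$. The translates $\{\vartheta\leq r\}+t_j$ are disjoint and lie in $\{\vartheta\leq4Kr\}$. Since $\{\vartheta\leq r\}$ is symmetric, each translate has $\gamma$-measure at least $e^{-1/4}\gamma\{\vartheta\leq r\}$. Hence $\gamma\{\vartheta\leq r\}\leq\frac2K\gamma\{\vartheta\leq4Kr\}$, and
\[
\rho_i(v,\epsilon)=\int_0^\infty\gamma\{\vartheta\leq\sqrt{2u}\}e^{-u}du\leq\frac2K\int e^{-2\mu\Theta}d\gamma+e^{-ck}.
\]
Since $1-\mu x\geq e^{-2\mu x}$ on $[0,1]$, we have $\E e^{-|yv|^2/\epsilon^2}\geq\int e^{-2\mu\Theta}d\gamma$. So the probability in question is at least $400(\rho_i(v,\epsilon)-e^{-ck})-e^{-L^2}$.
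\end{proof}

\begin{proposition}\label{prop:bounded}
Let $Z$ be as in Theorem \ref{thm:lsv}, with $C_1$ large. If $\|M\|\leq T$ and $T\geq n$, then $\Pp(\sigma_k(Z+M)\leq T^{-CL})\leq n^{-3}$.
\end{proposition}

\begin{proof}
Put $W=Z+M$, so that $\|W\|\leq2T$. Let $\epsilon_s=T^{-(D+5)s}$ and $s_*=\lceil8L\rceil+1$, and write $\rho=\max_i\rho_i$.

Suppose that $\sigma_k(W)\leq\epsilon_{s_*}/\sqrt k$. Then some row $W_i$ is within distance $\epsilon_{s_*}$ of the span of the others. Let $v$ be a unit vector annihilated by the other rows, chosen as a function of them. Then $|W_iv|\leq\epsilon_{s_*}$. By \eqref{eq:esseen}, the probability that this happens for some $i$ with $\rho(v,\epsilon_{s_*})\leq n^{-5}$ is at most $en^{-4}$. It remains to exclude unit vectors with
\begin{equation}\label{eq:bad}
\|Wv\|_\infty\leq\epsilon_{s_*},\qquad\rho(v,\epsilon_{s_*})>n^{-5}.
\end{equation}

\emph{Step 1: nearly sparse vectors.} Suppose that fewer than $\delta k$ coordinates of $v$ have modulus at least $\epsilon_1$. Restrict $v$ to a set $J$ of $\lceil\delta k\rceil$ coordinates that contains them. We find that some column of $W$ indexed by $J$ is within $6Tk\epsilon_1<\Delta/(2\sqrt k)$ of the span of the other columns indexed by $J$. By Lemma \ref{lem:odl}, this has probability at most $k\binom k{\lceil\delta k\rceil}(1-p/2)^{k/2}\leq e^{-ck}$ for a small constant $\delta$.

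\emph{Step 2: choice of a scale.} Let $v$ be any other unit vector satisfying \eqref{eq:bad}. Since $\rho\leq1$, there is a largest $s\in[2,s_*]$ with $\rho(v,\epsilon_{s-1})\leq2\rho(v,\epsilon_s)$, and for this $s$ we have $\rho(v,\epsilon_s)>n^{-5}$. So for some row $i$ and some power of two $\varrho\in[n^{-6},1]$, the vector $v$ lies in the compact set
\[
\mathcal V=\bigl\{\|v\|=1:\ \#\{l:|v_l|\geq\epsilon_1\}\geq\delta k,\ \ \rho_i(v,\epsilon_s)\geq\varrho,\ \ \rho(v,\epsilon_{s-1})\leq4\varrho\bigr\}.
\]
There are $O(kL^2)$ triples $(s,i,\varrho)$. Fix one, and let $\mathcal F$ be the event that some $v\in\mathcal V$ has $\|Wv\|_\infty\leq\epsilon_s$. It suffices to prove $\Pp(\mathcal F)\leq9\cdot2^{-k}$.

\emph{Step 3: adding thinned rows.} Let $a=\lfloor k/2\rfloor$, and let $y_1,\dots,y_a$ be thinned copies of row $i$, independent of each other and of $W$. On $\mathcal F$, let $v$ be the lexicographically first witness. Let $\mathcal G$ be the event that $\mathcal F$ holds, that $|y_rv|\leq L\epsilon_s$ for all $r$, and that each $y_r$ is at distance at least $\Delta/(2\sqrt k)$ from the span of the others. Given $W\in\mathcal F$, Lemma \ref{lem:lazy} shows that $q:=\Pp(|y_1v|\leq L\epsilon_s\mid W)\geq200\varrho$. By Lemma \ref{lem:odl}, the conditional probability of $\mathcal G$ is at least $q^a-aq^{a-1}(1-\mu p)^{k/2}\geq q^a/2$. Thus
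\begin{equation}\label{eq:Glow}
\Pp(\mathcal G)\geq\tfrac12(200\varrho)^a\,\Pp(\mathcal F).
\end{equation}

\emph{Step 4: discarding rows of $W$.} On $\mathcal G$, work modulo the span of the $y_r$, which is a space of dimension $k-a$. Among the images of the rows of $W$, choose a basis of their span with largest volume. Pad it to a set $B$ of $k-a$ rows. Every row $W_l$ can then be written as
\[
W_l=\sum_{l'\in B}c_{l'}W_{l'}+\sum_rc'_ry_r,\qquad|c_{l'}|\leq1.
\]
The last sum has norm at most $2T(k+1)$. The distance condition in $\mathcal G$ therefore gives $|c'_r|\leq4T(k+1)\sqrt k/\Delta$. Consequently, every vector $v'$ satisfying
\begin{equation}\label{eq:vprime}
|W_{l'}v'|\leq\epsilon_s\quad(l'\in B),\qquad|y_rv'|\leq L\epsilon_s\quad(r\leq a)
\end{equation}
also satisfies $|W_lv'|\leq T^{D+5}\epsilon_s=\epsilon_{s-1}$ for all $l\notin B$.

Now fix $B$, and let $v'$ be the lexicographically first element of $\mathcal V$ satisfying \eqref{eq:vprime}, if there is one. On $\mathcal G$ there is one, since $v$ qualifies. The vector $v'$ is independent of the $a$ rows outside $B$. By \eqref{eq:esseen} and the definition of $\mathcal V$, these rows all satisfy $|W_lv'|\leq\epsilon_{s-1}$ with probability at most $(4e\varrho)^a$. Summing over $B$ gives $\Pp(\mathcal G)\leq2^k(4e\varrho)^a$. Comparison with \eqref{eq:Glow} yields $\Pp(\mathcal F)\leq2^{k+1}18^{-a}\leq9\cdot2^{-k}$.
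\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lsv}]
Choose a square submatrix $M_{11}$ of $M$ that maximizes $|\det M_{11}|(n^3\tau)^{-r}$, where $r$ is its size. The empty submatrix is allowed and has determinant $1$. Write $M$ and $Z$ in the corresponding block form. Put $B=M_{11}^{-1}M_{12}$ and $B'=M_{21}M_{11}^{-1}$.

By maximality and Cramer's rule, the entries of $M_{11}^{-1}$ are at most $(n^3\tau)^{-1}$ in modulus, those of $B$ and $B'$ are at most $1$, and those of $M_{22}-M_{21}B$ are at most $n^3\tau$. In particular $\|M_{11}^{-1}\|\leq(n^2\tau)^{-1}$. By the definition of $\tau$, this forces $r\leq k-k_0$. Next,
\[
\begin{pmatrix}I&0\\-B'&I\end{pmatrix}(Z+M)\begin{pmatrix}I&-B\\0&I\end{pmatrix}=\begin{pmatrix}M_{11}+Z_{11}&Z_{12}-Z_{11}B\\Z_{21}-B'Z_{11}&Z_{22}+M''\end{pmatrix},
\]
where $M''$ does not involve $Z_{22}$ and $\|M''\|\leq n^4\tau+3n^3$. The upper left block has an inverse of norm at most $n^{-2}$, and the off-diagonal blocks have norm at most $2n^2$. So the Schur complement of the upper left block is $Z_{22}+M'$, where $M'$ is independent of $Z_{22}$ and $\|M'\|\leq n^5\tau$. Moreover,
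\[
\|(Z+M)^{-1}\|\leq n^C\bigl(1+\|(Z_{22}+M')^{-1}\|\bigr).
\]
The matrix $Z_{22}$ has size at least $k_0$. Condition on the other entries and apply Proposition \ref{prop:bounded} with $T=n^5\tau\leq\tau^6$.
\end{proof}

\section{Failure below the exponent \texorpdfstring{$1/3$}{1/3}}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Put $d=b_n/2$, $p=\Pp(\xi=0)$ and $r=\lceil3p^{-1}\log d\rceil$. We build a $2d$-regular directed graph, with loops allowed, and give each edge the variance $1/(2d)$.

Take layers $V_1,\dots,V_m$ of $d$ vertices each. Include all edges from $V_t$ to $V_t$, and for $t<m$ all edges from $V_t$ to $V_{t+1}$. For each of the $d^2$ pairs $(x,y)\in V_m\times V_1$, add a chain of $r$ new blocks. The $t$-th block of a chain is a complete directed graph on two halves of $d$ vertices, with one edge $o_t\to e_t$ between the halves removed. The chain is joined up by the \emph{links}
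\[
x\to e_1,\qquad o_1\to e_2,\qquad\dots,\qquad o_{r-1}\to e_r,\qquad o_r\to y.
\]
Every vertex now has in-degree and out-degree $2d$.

The chains use $2d^3r=o(n)$ vertices. Choose $m$ so that the number of unused vertices lies in $[2d,3d)$, and make these vertices a separate complete block with constant variances and row sums one. The resulting profile is doubly stochastic with bandwidth $b_n$. If $d\geq\log^5n$, then the layers, the halves and the extra block form a tiling.

With probability at least $1-d^2(1-p)^r\geq1-1/d$, every chain contains a link whose entry is zero. On this event, no cycle of nonzero entries meets both a layer and its complement. The spectrum of $X$ then contains the spectra of the $m$ diagonal blocks $X_{V_t,V_t}$, which account for $n-o(n)$ eigenvalues. Each of these blocks is a $d\times d$ matrix with i.i.d.\ entries of variance $1/(2d)$. By the circular law \cite{TV10}, its spectral distribution, integrated against any bounded continuous function, converges in $L^1$ to the corresponding integral for the uniform measure on the disk of radius $2^{-1/2}$. The same is therefore true of the average over the blocks.
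\end{proof}

\end{document}
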